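# A Quantum BGW Theorem: Perfect Security against Fewer than $n/4$ Corruptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a protocol by which $n$ players evaluate any quantum circuit with zero error while an unbounded, adaptive adversary controls any $t<n/4$ of them. Output delivery is guaranteed, and the worst-case running time is polynomial. The players can also store a state and choose its recipient later. This gives zero-error verifiable quantum secret sharing for $t<n/4$, which matches the impossibility bound of Crépeau, Gottesman and Smith and settles their 2002 question at the exact threshold. The best previous zero-error protocol tolerates an inverse polylogarithmic fraction of corrupt players.

## 1. Introduction

The theorem of Ben-Or, Goldwasser and Wigderson (BGW) [1] says that $n$ players joined by private channels can compute any classical function while fewer than $n/3$ of them cheat. Its security is *perfect*: a real execution is exactly equivalent to an interaction with a trusted party. If a broadcast channel and a small error probability are allowed, any honest majority suffices [2].

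For quantum data, the threshold for perfect security has been unknown. Crépeau, Gottesman and Smith [3] constructed verifiable quantum secret sharing (VQSS) for $t<n/4$ cheaters and multiparty quantum computation for $t<n/6$. Ben-Or et al. [4] then reached $t<n/2$ for both tasks. These protocols have exponentially small but positive error.

Zero-error VQSS is impossible for $t\ge n/4$ [3], and achieving zero error was posed as an open problem in [3, Section 6]. Recently, Bafna, Nguyen and Zhang [5] achieved it against an inverse polylogarithmic fraction of corrupt players. We prove that it can be achieved for every $t<n/4$.

**Motivating Zero Error**: A perfect guarantee survives conditioning on any event, however unlikely. Such guarantees are needed in the application of [5] to Hamiltonian gap amplification, where faults can postselect.

The usual verification methods cannot provide this, because they use random challenges that a cheater guesses with positive probability. BGW avoids challenges by giving each value to two players, who compare their copies. For quantum shares, comparing values in one basis destroys the information needed in the other.

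**Technical Challenges and Contributions**: Our main result, Theorem 4.1, is a perfect emulation of a trusted quantum computer. Before any input is used, the players prepare resource states and test them. A successful test certifies that a subsystem is exactly in a prescribed pure state, and hence uncorrelated with the adversary. A failed test names at most four players, one of whom is corrupt. Removing four players together with one cheater preserves the inequality $n>4t$. The construction has three main ingredients:

1. **Certifying encoded states.** Every player deals an encoded zero. A fixed linear transformation mixes these encodings, and some of the results are measured. The checks involve no random choice.

2. **Locating a cheater from phase errors.** When the phase test fails, there is no classical record of what was dealt, and both dealers and holders may have lied. We extract two suspects from the syndrome using a linear space of bivariate error locators (Lemma 3.2).

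3. **Magic states beyond $n/6$.** Transversal multiplication of three polynomials requires degree below $n/3$, and then only about $n/6$ phase errors can be uniquely decoded. We use folded codes and confine all possible errors to a space of dimension four. Four coordinates then expose every one of them (Lemma 4.1).

**Applications**: Section 5 derives two consequences.

- Zero-error VQSS among $n\ge4$ players exists if and only if $t<n/4$.
- For $t<n/4$, every Clifford+$T$ circuit can be evaluated with perfect security and guaranteed output delivery.

## 2. Preliminaries

### 2.1 Qudits and Local Reasoning

Fix $F=\mathbb F_q$, where $q$ is the least power of two exceeding $45n$. Put $\chi(a)=(-1)^{\mathrm{Tr}\,a}$, where $\mathrm{Tr}$ is the trace to $\mathbb F_2$. A *qudit* has basis $|a\rangle$, $a\in F$. For a vector $v$ and an invertible matrix $M$ over $F$, define

$$X^v|x\rangle=|x+v\rangle,\quad Z^v|x\rangle=\chi(v\cdot x)|x\rangle,\quad U_M|x\rangle=|Mx\rangle,\quad \mathsf F|a\rangle=q^{-1/2}\sum_b\chi(ab)|b\rangle .$$

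The Fourier transform $\mathsf F$ is an involution exchanging $X^a$ and $Z^a$. A measurement in the Fourier basis with outcome $z$ selects the eigenvalue $\chi(v\cdot z)$ of $X^v$. We use two elementary principles of local reasoning.

**Fact 2.1.** *Suppose that the state of a register $R$ is supported in a subspace $\mathcal V$.*

1. *This remains true after any operation on other registers, even conditioned on its outcome.*
2. *If $\dim\mathcal V=1$, then $R$ is in a tensor product with all other registers.*

Both follow because the projection onto $\mathcal V$ fixes the joint state and commutes with operators elsewhere. They correspond to the rules Const and Frame of quantum separation logic [6], for projections and for rank-one postconditions respectively.

**Summary of Notations.**

- $\mathcal P_k$: the polynomials over $F$ of degree less than $k$.
- $\mathcal P_{k,l}$: the polynomials in $x,y$ of $x$-degree less than $k$ and $y$-degree less than $l$.
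- $\mathcal P_kJ$: the span of the products $fg$ with $f\in\mathcal P_k$ and $g\in J$.
- $D^H$: the words of a code $D$ that are supported in the set $H$.

We usually omit normalization factors.

### 2.2 Protocols and Perfect Security

The players have secure pairwise quantum channels and a classical broadcast channel; Remark 4.1 removes the latter. Each synchronous round has three stages.

1. Honest players compute and emit messages.
2. The adversary sees the broadcasts and the messages addressed to corrupt players. It may corrupt further players, up to $t$ in total, obtaining their registers and their undelivered incoming and outgoing messages. It then chooses the messages of all corrupt players.
3. Messages are delivered. Missing or malformed messages are replaced by defaults.

The adversary is computationally unbounded and also acts as the environment. It supplies the honest inputs, possibly entangled with its own state, in the rounds in which they are used, and it receives the honest outputs.

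**Definition 2.1 (Perfect emulation).** A protocol $\Pi$ *perfectly emulates* a protocol $\Pi'$ if there is a simulator with the following property. For every adversary, its final state after interacting with $\Pi$ equals its final state after interacting with $\Pi'$ through the simulator. The simulator corrupts the same players as the adversary and never rewinds it. We allow $\Pi'$ to be padded with idle rounds.

This is the zero-error form of composable security [7]. Emulation is transitive, since simulators can be chained.

**Definition 2.2 (Trusted machines).** A trusted machine is an incorruptible party that executes a public sequence of instructions. Each instruction may depend on earlier public events.

- The *quantum computer* $\mathbf Q$ stores qubits. It can create $|0\rangle$, apply a Hadamard, $T$ or CNOT gate, and measure a qubit and announce the result. It can also take a qubit from a player or release a qubit to a player.
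- The *linear machine* $\mathbf L$ stores qudits. It can create $|0\rangle$, apply $X^a$, $Z^a$, $\mathsf F$ or a one- or two-qudit gate $U_M$, and measure a qudit and announce the result. It can also release a qudit to a player.

As in [4], a player gives a qudit to $\mathbf L$ by teleportation. The machine releases half of $\sum_a|a,a\rangle$, the player broadcasts the outcome of a Bell measurement, and the machine corrects the other half.

A *branch* of an execution fixes all classical outcomes, including who is corrupted and when. After purifying the initial state and fixing Kraus operators, a branch is an unnormalized vector. Let $A$ be the set of players corrupted by its end. The branch is then obtained by letting the others follow the protocol, while linear maps act on the registers accessible to $A$ and the adversary. Proving a subspace assertion for every nonzero branch therefore covers adaptive corruption.

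### 2.3 Brief Review of Player Elimination and Polynomial Codes

We use the player elimination technique of Hirt, Maurer and Przydatek [8]. A *committee* is a set $\Gamma$ of $m=4\tau+1$ players, at most $\tau$ of whom are ever corrupted. Initially it consists of the first $4t+1$ players, and $\tau=t$.

Suppose that a set of at most four members is known to contain a corrupt player. We *shrink* the committee by removing four members that include this set and decreasing $\tau$ by one. At least $t-\tau$ corrupt players then lie outside $\Gamma$, so it remains a committee. Shrinking happens at most $t$ times.

Identify $\Gamma$ with $\{1,\dots,m\}$ and fix distinct nonzero $\alpha_1,\dots,\alpha_m\in F$. Lagrange interpolation gives nonzero $\lambda_j$ with $\sum_j\lambda_jh(\alpha_j)=h(0)$ for all $h\in\mathcal P_m$. In characteristic two we may put $w_j=\sqrt{\lambda_j}$. Define

$$\mathrm{ev}(f)=(w_jf(\alpha_j))_{j\in\Gamma},\qquad C=\mathrm{ev}(\mathcal P_{2\tau+1}),\qquad C_0=\{\mathrm{ev}(f)\in C:f(0)=0\}.$$

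We call $f(0)$ the *secret* of $\mathrm{ev}(f)$. The inner product of two words of $C$ is the product of their secrets, so $C_0^\perp=C$ by dimension. The code $C$ has distance $2\tau+1$, and $\tau$ errors can be decoded in polynomial time. The quantum polynomial code [9] encodes $|s\rangle$ as

$$|\bar s\rangle=\sum_{f\in\mathcal P_{2\tau+1},\ f(0)=s}|\mathrm{ev}(f)\rangle .$$

For $H\subseteq\Gamma$, duality gives

$$y\perp C_0^H\iff y\text{ agrees on }H\text{ with a word of }C,\tag{1}$$

$$y\perp C^H\iff y\text{ agrees on }H\text{ with a word of }C_0.\tag{2}$$

## 3. Zero-Error Emulation of the Linear Machine

Throughout this section, $A$ and $H$ denote the corrupt and honest members of the committee. The proofs are in Appendix A.

### 3.1 Blocks and Their Logical Qudits

A *block* consists of one qudit per member. Our assertions about a block refer only to its honest qudits, so Fact 2.1 protects them from the adversary.

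**Definition 3.1.** Let $\mathcal V_H$ be the subspace of the honest qudits fixed by all $X^v$ and $Z^v$ with $v\in C_0^H$. A block is *valid* if its honest qudits are supported in $\mathcal V_H$. It is a *zero block* if it is also fixed by all $Z^v$ with $v\in C^H$.

Validity is the condition called $\mathcal C_B$ in [3]. Choose $u\in C^H$ with secret $1$, for example $u=\mathrm{ev}\big(\prod_{i\in A}(1-x/\alpha_i)\big)$. Since $u\cdot u=1$, the *logical Paulis* $X^{au},Z^{au}$ satisfy the Pauli relations of one qudit. They preserve $\mathcal V_H$, and their action there does not depend on the choice of $u$. They therefore define a factorization

$$\mathcal V_H=\mathcal L\otimes\mathcal G_H,$$

where $\mathcal L$ is the *logical qudit*. In a zero block, $\mathcal L$ is in the state $|0\rangle$. The factor $\mathcal G_H$ may be entangled with the adversary.

To apply a gate *transversally*, each member $j$ applies it to its own qudits, using $X^{aw_j}$ and $Z^{aw_j}$ in place of $X^a$ and $Z^a$.

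**Lemma 3.1.** *Valid blocks have the following properties.*

1. *Corrupting another member preserves validity and acts as the identity on $\mathcal L$.*
2. *A transversal gate of $\mathbf L$ preserves validity. It is the tensor product of that gate on the logical qudits and a unitary on the factors $\mathcal G_H$.*
3. *Measuring the honest qudits gives a word that agrees on $H$ with a word of $C$. The secret of that word is the outcome of measuring $\mathcal L$.*
4. *An efficient decoder, independent of $A$, outputs $\mathcal L$ when given all $m$ qudits. Its remaining output depends only on $\mathcal G_H$ and the qudits of $A$.*

### 3.2 Preparing Zero Blocks

Let $V=(\alpha_i^k)_{i\in\Gamma,\ 0\le k\le4\tau}$. This matrix maps the coefficients of a polynomial to its values.

**Protocol 1.**

1. Each member $i$ prepares $|\bar0\rangle$ and sends its $j$th qudit to member $j$. The qudits form an array in which $i$ dealt row $i$ and $j$ holds column $j$.
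2. Each member applies $U_{V^{-1}}$ to its column. The rows are now indexed by $k=0,\dots,4\tau$.
3. *Shift test.* The members measure rows $3\tau+1,\dots,4\tau$ in the computational basis and broadcast the results, giving words $y_k$. The test passes if every $y_k\in C_0$. Otherwise they measure and broadcast all other rows in the same basis, and stop.
4. *Phase test.* The members measure rows $0,\dots,\tau-1$ in the Fourier basis and broadcast the results, giving words $z_k$. The test passes if every $z_k\in C$. Otherwise they measure and broadcast rows $\tau,\dots,3\tau-1$ in the same basis, and stop.
5. The output is row $\tau$.

**Proposition 3.1.** *If both tests pass, the output is a zero block. If a test fails, the broadcasts determine in polynomial time a set of at most two members that contains a corrupt one.*

Each test uses only $\tau$ rows, enough to detect errors by $\tau$ dealers. This economy matters: at least $3\tau$ rows remain available to diagnose a failed phase test.

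### 3.3 Locating a Cheater

A failed phase test gives a syndrome generated by errors in the rows and columns of $A$. For $B\subseteq\Gamma$, write $\Lambda_B(x)=\prod_{i\in B}(x-\alpha_i)$.

**Definition 3.2.** Let $\tau\ge1$ and let $S$ be a linear functional on $\mathcal P_{3\tau,2\tau}$. A set $B\subseteq\Gamma$ *explains* $S$ if $|B|=\tau$ and

$$S\big(\Lambda_B(x)\Lambda_B(y)h\big)=0\qquad\text{for all }h\in\mathcal P_{2\tau,\tau}.$$

**Lemma 3.2 (Two suspects).** *Given a nonzero $S$ that some set explains, one can compute in polynomial time a set of at most two members that meets every set explaining $S$.*

The condition in Definition 3.2 is quadratic in $\Lambda_B$. The algorithm relaxes it to a linear condition on a bivariate polynomial and never needs to find an explaining set.

### 3.4 Perfect Emulation

Suppose that $\mathbf L$ will execute at most $s$ instructions. The players run $s$ copies of Protocol 1 in parallel. If any copy fails, they shrink the committee, discard all copies and start again. After at most $t+1$ attempts they hold $s$ zero blocks. They then execute instructions as follows:

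- To create a qudit, take an unused zero block.
- To apply a gate, apply it transversally.
- To measure, measure the block, broadcast the results and decode the secret.
- To release a qudit, send the block to the recipient, who decodes it.

**Theorem 3.1.** *Let $t<n/4$. Every protocol that uses at most $s$ instructions of $\mathbf L$ is perfectly emulated by the protocol obtained through these replacements. The overhead and the simulator's running time are polynomial in $n$ and $s$, and the preparation takes $O(t+1)$ rounds.*

## 4. From the Linear Machine to Universal Computation

By Theorem 3.1, we may now assume that $\mathbf L$ is available. The players will supply its missing non-Clifford resources. We start with a fresh committee of $4t+1$ suppliers. The proofs are in Appendix B.

### 4.1 Preparing Magic States

Our target is the state

$$|\mathrm{CCZ}\rangle=\sum_{a,b,c\in F}\chi(abc)|a,b,c\rangle .$$

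For a committee of size $m=4\tau+1$, set $N=45m$ and $d=60\tau$. Then $3d<N<q$. Let $\gamma$ generate $F^\times$ and put $\beta_v=\gamma^v$ for $0\le v<N$. Divide the positions into $m$ groups of $45$ consecutive positions, one group per member. Let $\mu_v\ne0$ be the Lagrange coefficients with $\sum_v\mu_vh(\beta_v)=h(0)$ for all $h\in\mathcal P_N$.

The *$Z$-check* of a vector $p\in F^N$ adds $p\cdot x$ into a fresh qudit and measures that qudit. The *$X$-check* is its Fourier conjugate. Both can be performed by $\mathbf L$.

**Protocol 2.**

1. $\mathbf L$ prepares three registers, each in the state $\sum_{f\in\mathcal P_{d+1}}|f(\beta_0),\dots,f(\beta_{N-1})\rangle$.
2. $\mathbf L$ releases to each member its positions in all three registers. At position $v$, the member applies $|a,b,c\rangle\mapsto\chi(\mu_vabc)|a,b,c\rangle$. It then teleports the qudits back.
3. On each register, for $1\le k\le d$, $\mathbf L$ performs the $X$-check of $(\beta_v^k)_v$ and the $Z$-check of $(\mu_v\beta_v^k)_v$.
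4. If all outcomes are zero, $\mathbf L$ converts each register from values to coefficients and keeps the three constant coefficients.

**Proposition 4.1.** *If all outcomes are zero, the output is exactly $|\mathrm{CCZ}\rangle$. Otherwise the outcomes determine in polynomial time a set of at most four members that contains a corrupt one.*

### 4.2 Four Suspects Suffice

View $e\in F^N$ as the functional $e(f)=\sum_ve_vf(\beta_v)$ on polynomials. Call $e$ *sparse* if it is supported in at most $\tau$ groups.

**Lemma 4.1 (Four suspects).** *Given a nonzero functional $\sigma$ on $\mathcal P_d$, one can compute in polynomial time a set of at most four positions such that every sparse $e$ with $e|_{\mathcal P_d}=\sigma$ is nonzero at one of them.*

The proof uses the linear-algebraic list decoder of Guruswami and Wang [10], in syndrome form, to place all candidates in a space of dimension at most four. We then take an information set of that space. Four is exactly the number of players that we can afford to remove.

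### 4.3 Qubit Gates

We embed a qubit in a qudit as the span of $|0\rangle$ and $|1\rangle$.

**Proposition 4.2.** *After an input-independent preparation with worst-case cost $\mathrm{poly}(n,s)$, the machine $\mathbf L$ can apply any $s$ Hadamard, $T$ and CNOT gates exactly to embedded qubits. The players do nothing during these gates, and the distribution of the announced outcomes does not depend on the data.*

The states $|\mathrm{CCZ}\rangle$ provide Toffoli and Hadamard gates. To obtain the remaining phases, the machine compares one qubit with a reference qubit from each player and takes a majority vote.

### 4.4 Perfect Security

**Theorem 4.1 (Main theorem).** *Let $t<n/4$. For every $s$, there is a protocol without a trusted party that perfectly emulates $\mathbf Q$ for up to $s$ instructions, against an unbounded, rushing, adaptive adversary corrupting at most $t$ players. The protocol and its simulator run in worst-case time $\mathrm{poly}(n,s)$.*

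Honest players need only Clifford+$T$ circuits with classical control.

**Remark 4.1.** The broadcast channel is unnecessary. Each round of our protocol uses either broadcast or private messages. Since $t<n/3$, a broadcast round can be replaced by deterministic polynomial-time Byzantine agreement [11]. A simulator runs the agreement protocol on the values it sees. For a sender corrupted in the meantime, it substitutes the agreed value, as the model of Section 2.2 allows.

## 5. Applications: Secret Sharing and Circuit Evaluation

### 5.1 Verifiable Quantum Secret Sharing

In ideal VQSS [3], a trusted party takes a state from a dealer and later releases it to a recipient. The recipient is named only after the sharing phase. These are two instructions of $\mathbf Q$, so Theorem 4.1 gives the positive half of the following result. The negative half is due to [3], and we recall its proof in Appendix C.

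**Corollary 5.1.** *For $n\ge4$, perfectly secure VQSS against $t$ corruptions exists if and only if $t<n/4$.*

In particular, the threshold of Theorem 4.1 is optimal.

For VQSS alone, Section 3 suffices. The dealer teleports a qudit into $\mathbf L$, which needs two zero blocks. With a broadcast channel, sharing takes $O(t+1)$ rounds, $O(n^3)$ transmitted qudits and $O(n^3)$ broadcast field elements. Reconstruction takes one round.

### 5.2 Circuit Evaluation

The machine $\mathbf Q$ can take inputs, run a circuit and release outputs, and corrupt players cannot stop it. Theorem 4.1 therefore gives:

**Corollary 5.2.** *For $t<n/4$, every $n$-party Clifford+$T$ circuit can be evaluated with perfect security and guaranteed output delivery, in time polynomial in $n$ and the circuit size.*

## 6. Discussion and Related Work

### 6.1 Scope of the Threshold

The lower bound uses the ability to store a state and name its recipient later. It applies to VQSS and hence to $\mathbf Q$. We do not claim that $n/4$ is optimal for evaluating a single circuit whose inputs and recipients are all fixed in advance.

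### 6.2 Related Work

The protocols of [3, 4] verify states by random challenges, as does the protocol of Lipinska, Ribeiro and Wehner [12] for $t<n/4$. All have positive error.

The closest work is that of Bafna, Nguyen and Zhang [5], whose zero-error protocol tolerates an inverse polylogarithmic fraction of corruptions. It also tolerates faulty links, which we do not consider. Its parameters depend on those of the underlying quantum locally testable codes and improve with better codes. Our construction needs no such codes and reaches the exact threshold.

Adversarial fault tolerance studies a related model in which errors may move over time [13, 14]. Gay and Jeronimo [14] tolerate a constant fraction of faults exactly, assuming encoded inputs, ideal final decoding and noiseless classical computation. In our setting, the validity of a dishonest dealer's encoding is part of what must be established.

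Several of our tools have earlier sources. Mixing the contributions of all dealers and opening some of the results follows the classical protocol of Beerliová-Trubíniová and Hirt [15]. Lemma 3.2 belongs to the family of error-locator arguments; Golowich and Guruswami [16] give a decoder for the related dual tensor products of Reed–Solomon codes. Reed–Solomon codes were used for magic-state distillation in [17], and folded quantum Reed–Solomon codes for approximate error correction in [18]. The gate injections are standard [19, 20].

## 7. Conclusion

We have shown that a trusted quantum computer can be emulated efficiently and with zero error whenever fewer than a quarter of the players are corrupt, and that this threshold is exact. Three questions remain.

(1) Can zero-error VQSS at this threshold be achieved in a constant number of rounds?

(2) Can a single circuit be evaluated with zero error for some $n/4\le t<n/3$?

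(3) How far can the communication per gate be reduced by encoding many qudits in one block?

---

# Supplementary Material and Deferred Proofs

## Appendix A. The Linear Machine: Deferred Proofs for Section 3

### A.1 Proof of Lemma 3.1

(1) Let $H'=H\setminus\{j\}$. Since $C_0^{H'}\subseteq C_0^H$, we have $\mathcal V_H\subseteq\mathcal V_{H'}\otimes\mathbb C^q$. A vector $u\in C^{H'}$ with secret $1$ defines the logical Paulis for both sets. The inclusion intertwines these operators, so it is the identity on $\mathcal L$ tensored with an isometry on $\mathcal G_H$.

(2) Transversal $\mathsf F$ exchanges $X^v$ and $Z^v$ for every $v$. Write $c\otimes v$ for the vector equal to $c_iv$ on block $i$. Transversal $U_M$ conjugates $X^{c\otimes v}$ to $X^{Mc\otimes v}$, and $Z^{c\otimes v}$ to $Z^{M^{-\mathsf T}c\otimes v}$. For the Pauli gates, $w=\mathrm{ev}(1)$ satisfies $w\cdot v=0$ for $v\in C_0^H$ and $w\cdot u=1$.

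Thus each transversal gate preserves validity and conjugates the logical Paulis as the intended gate does. Its quotient by the intended logical gate commutes with all logical Paulis, and so acts only on the factors $\mathcal G_H$.

(3) Validity forces the outcome $y$ to be orthogonal to $C_0^H$. By (1) in Section 2.3, it agrees on $H$ with some $c\in C$. The secret of $c$ is $u\cdot c=u\cdot y$, which is the value measured by the operators $Z^{au}$.

(4) This argument is essentially that of [3, Section 2]. Consider the vectors $X^eZ^{e'}|\bar s\rangle$ with $e,e'$ supported in $A$. They lie in $\mathcal V_H\otimes(\mathbb C^q)^{\otimes A}$. Distinct pairs $(e,e')$ have distinct syndromes, because $C$ has distance $2\tau+1$, so the vectors are orthogonal.

There are $q^{1+2|A|}$ of them. Since $\dim C_0^H=2\tau-|A|$, the space containing them has dimension $q^{m-2(2\tau-|A|)}=q^{1+2|A|}$. They therefore form a basis.

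The logical Paulis are supported in $H$, so they act only on the label $s$. The usual decoder measures the syndrome, finds $(e,e')$ by Reed–Solomon decoding, undoes the error and inverts the encoding. It outputs the label $s$ coherently and retains only information about $(e,e')$. ∎

### A.2 Proof of Lemma 3.2

**Step 1: The algorithm.** Compute the linear space

$$I=\{\Phi\in\mathcal P_{\tau+1,\tau+1}:\ S(\Phi h)=0\text{ for all }h\in\mathcal P_{2\tau,\tau}\}.$$

It contains $\Lambda_B(x)\Lambda_B(y)$ for every explaining set $B$. For $j\in\Gamma$, define two subspaces of $\mathcal P_{\tau+1}$:

$$J_j=\{\Phi(\cdot,\alpha_j):\Phi\in I\},\qquad J'_j=\{\Phi(\alpha_j,\cdot):\Phi\in I\}.$$

Call such a subspace $J$ *deficient* if $\mathcal P_\tau J\ne\mathcal P_{2\tau}$.

Find a member $j$ and a deficient $J\in\{J_j,J_j'\}$. If all polynomials in $J$ vanish at some $\alpha_i$, output $\{i,j\}$ for one such $i$. Otherwise output $\{j\}$. All of this is linear algebra of polynomial size.

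**Step 2: A deficient space exists.** Fix an explaining set $B$ and write $\Lambda=\Lambda_B$. Let $\ell_j\in\mathcal P_\tau$, $j\in B$, be the Lagrange basis for its points. Define $S'(h)=S(\Lambda(x)h)$ on $\mathcal P_{2\tau,2\tau}$.

Suppose first that $S'\ne0$. It vanishes on $\Lambda(y)\mathcal P_{2\tau,\tau}$, the kernel of restriction to the lines $y=\alpha_j$, $j\in B$. Hence

$$S'(h)=\sum_{j\in B}\sigma_j\big(h(\cdot,\alpha_j)\big)$$

for functionals $\sigma_j$ on $\mathcal P_{2\tau}$. Choose $j$ with $\sigma_j\ne0$. For $\Phi\in I$ and $f\in\mathcal P_\tau$,

$$\sigma_j\big(f\,\Phi(\cdot,\alpha_j)\big)=S'\big(f(x)\ell_j(y)\Phi\big)=S\big(\Phi\cdot\Lambda(x)f(x)\ell_j(y)\big)=0,$$

because $\Lambda(x)f(x)\ell_j(y)\in\mathcal P_{2\tau,\tau}$. So $J_j$ is deficient.

Suppose instead that $S'=0$. Then $S$ vanishes on the kernel of restriction to the lines $x=\alpha_j$, $j\in B$. Hence $S(h)=\sum_{j\in B}\sigma'_j(h(\alpha_j,\cdot))$ for functionals $\sigma'_j$ on $\mathcal P_{2\tau}$. Since $S\neq0$, some $\sigma'_j\neq0$. For $\Phi\in I$ and $g\in\mathcal P_\tau$,

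$$\sigma'_j\big(g\,\Phi(\alpha_j,\cdot)\big)=S\big(\Phi\cdot\ell_j(x)g(y)\big)=0.$$

So $J'_j$ is deficient.

**Step 3: The output meets every explaining set.** Let $j,J$ be the algorithm's choice, and let $B$ be any explaining set. If $j\in B$, we are done. Otherwise $\Lambda_B(\alpha_j)\neq0$, so $\Lambda_B\in J$. Thus $\mathcal P_\tau J$ contains $\mathcal P_\tau\Lambda_B$, the kernel of the evaluation map $\mathcal P_{2\tau}\to F^B$.

Suppose that for each $i\in B$ some $p_i\in J$ has $p_i(\alpha_i)\ne0$. With $\ell_i$ the Lagrange basis for $B$, the products $\ell_ip_i$ would map to a basis of $F^B$. This would give $\mathcal P_\tau J=\mathcal P_{2\tau}$, contrary to deficiency.

Hence $J$ has a common zero among the points of $\Gamma$, and the algorithm outputs $\{i,j\}$ for some common zero $\alpha_i$. Since $\Lambda_B\in J$, we have $i\in B$. ∎

### A.3 Proof of Proposition 3.1

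Fix a nonzero branch. Let $A$ be the members corrupted by its end, and let $H=\Gamma\setminus A$. Then $|H|\ge3\tau+1$.

**Step 1: Syndromes.** On each row, consider the operators $Z^v$ for $v\in C^H$ and $X^v$ for $v\in C_0^H$. They commute and act only on honest columns.

Decompose the vector obtained after step 1 of the protocol into their joint eigenspaces. Each component is labelled by $F$-linear functionals $a_i:C^H\to F$ and $b_i:C_0^H\to F$. On row $i$, the eigenvalue of $Z^v$ is $\chi(a_i(v))$ and that of $X^v$ is $\chi(b_i(v))$.

These operators fix $|\bar0\rangle$, and the adversary never touches a qudit sent between two members of $H$. By Fact 2.1, every nonzero component satisfies

$$a_i=0\ \text{ and }\ b_i=0\qquad(i\in H).\tag{3}$$

After $U_{V^{-1}}$ is applied, row $k$ of this component has syndromes $a'_k,b'_k$, where

$$a_i=\sum_{k=0}^{4\tau}\alpha_i^k\,a'_k,\qquad b'_k=\sum_{i\in\Gamma}\alpha_i^k\,b_i.\tag{4}$$

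The first identity is the change of basis itself. The second follows from $X^{c\otimes v}U_{V^{-1}}=U_{V^{-1}}X^{Vc\otimes v}$.

From then on, the honest columns are subjected only to the prescribed measurements, which commute with all the adversary's maps. A component can therefore contribute to the branch only if, for each row measured in the respective basis,

$$y_k\cdot v=a'_k(v)\quad(v\in C^H),\qquad z_k\cdot v=b'_k(v)\quad(v\in C_0^H).\tag{5}$$

False broadcasts do not affect (5), since $v$ is supported in $H$. As the branch is nonzero, at least one component satisfies (3)–(5).

**Step 2: Both tests pass.** Consider any contributing component. By (5), $a'_k=0$ for $k>3\tau$. For each $v$, the polynomial $\sum_ka'_k(v)x^k$ has degree at most $3\tau$. By (3) and (4) it vanishes at at least $3\tau+1$ points, so it is zero.

Likewise $b'_k=0$ for $k<\tau$. At most $\tau$ of the $b_i$ are nonzero, so the Vandermonde system (4) forces them all to vanish.

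Only the component with zero syndromes contributes. Row $\tau$ has not been measured, so it is a zero block.

**Step 3: The shift test fails.** All the $y_k$ are now public. Put $x_i=\sum_k\alpha_i^ky_k$. Some $y_k$ is outside $C_0$ and $V$ is invertible, so we can choose $i$ with $x_i\notin C_0$.

If $i\in H$, then (3)–(5) give $x_i\perp C^H$. By (2), $x_i$ then differs from a word of $C_0$ only in $A$.

Accordingly, if $x_i$ is not within distance $\tau$ of $C_0$, output $\{i\}$. Otherwise choose a position $j$ where it differs from the unique nearest codeword, and output $\{i,j\}$. In both cases the output meets $A$.

**Step 4: The phase test fails.** Now $\tau\ge1$ and $z_0,\dots,z_{3\tau-1}$ are public. Define a functional on $\mathcal P_{3\tau,2\tau}$ by

$$S\big(x^kg(y)\big)=z_k\cdot\mathrm{ev}\big(y\,g(y)\big).$$

The vectors $\mathrm{ev}(y\,g)$ range over $C_0$, and some $z_k$ is outside $C=C_0^\perp$. Hence $S\ne0$.

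Let $B\supseteq A$ have size $\tau$. For $f\in\mathcal P_{2\tau}$ and $g\in\mathcal P_\tau$, the vector $v=\mathrm{ev}(y\,\Lambda_B\,g)$ belongs to $C_0^H$. By (4) and (5),

$$S\big(\Lambda_B(x)f(x)\Lambda_B(y)g(y)\big)=\sum_{i\in\Gamma}\Lambda_B(\alpha_i)f(\alpha_i)\,b_i(v)=0.$$

Indeed, $\Lambda_B(\alpha_i)=0$ for $i\in A$ and $b_i=0$ for $i\in H$. So every such $B$ explains $S$.

Output the set given by Lemma 3.2. If it missed $A$, we could choose $B\supseteq A$ missing it too, since $m-2\ge\tau$. This would contradict the lemma. ∎

### A.4 Proof of Theorem 3.1

Proposition 3.1 applies to each parallel copy, since the other copies act on other registers. The preparation therefore ends, after at most $t+1$ attempts, with a committee holding $s$ zero blocks. Later corruptions leave them zero blocks.

**The simulator.** It runs the honest players' part of the emulation, including the preparation, against the adversary. It forwards the other messages of the original protocol. When a player is corrupted, it hands over both that player's original registers and its simulated registers.

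The simulator holds the honest qudits of every block, so it can swap a qudit into $\mathcal L$. This is efficient: the linear bijection $x\mapsto(u\cdot x,\ x-(u\cdot x)u)$ from $F^H$ to $F\oplus u^\perp$ places $\mathcal L$ in its first coordinate. It performs such a swap in two situations.

- When $\mathbf L$ announces a measurement outcome $a$, it swaps $|a\rangle$ into the corresponding block before the simulated members measure.
- When $\mathbf L$ releases a qudit to a player who is corrupt, or is corrupted before delivery, it obtains that qudit. It swaps the qudit into the block before handing the honest shares to the adversary.

**The invariant.** Call a block *live* if it represents a current register of $\mathbf L$. We claim that all live blocks are valid and that the following two joint states are equal:

- in the real execution, the logical qudits of the live blocks together with everything else;
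- in the simulated execution, the registers of $\mathbf L$ together with everything else, after tracing out the simulator's own live logical qudits.

The claim holds after preparation, when no block is live. We check each possible step.

*Adversarial actions and steps of the original protocol.* These do not act on the honest qudits of a live block, and they are the same in both executions. New corruptions are covered by Lemma 3.1(1).

*Creation.* The new logical qudit is $|0\rangle$. By Fact 2.1 it is a tensor factor, just like the new register of $\mathbf L$.

*Gates.* By Lemma 3.1(2), the logical qudits undergo the gate applied by $\mathbf L$. The remaining factors undergo the same unitary in both executions.

*Measurement.* By Lemma 3.1(3), the honest measurement refines the measurement of $\mathcal L$, so measuring $\mathcal L$ first changes nothing. The invariant gives the same outcome $a$, with the same conditional state, in both executions. After the simulator's swap, the entire block is the same in both. At most $\tau$ broadcast entries are changed, even counting corruptions in this round, so all honest players decode $a$.

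*Release.* If the recipient is corrupted before delivery, the swap again makes the entire block the same in both executions. Otherwise Lemma 3.1(4) shows that the real recipient obtains $\mathcal L$, while the ideal recipient obtains the register of $\mathbf L$. The simulator decodes its own block, discards the decoded qudit and keeps the decoder's other records for a possible later corruption. Those records do not depend on $\mathcal L$.

The invariant thus holds to the end, and the adversary's final states are equal. ∎

## Appendix B. Universal Computation: Deferred Proofs for Section 4

### B.1 Proof of Lemma 4.1

**Step 1: An annihilating operator.** Find polynomials $Q_0,\dots,Q_3$ of degree at most $12\tau$, not all zero, such that

$$(Df)(x)=\sum_{j=0}^3Q_j(x)f(\gamma^jx)\qquad\text{satisfies}\qquad\sigma(Df)=0\ \text{ for all }f\in\mathcal P_{48\tau}.$$

Here $Df\in\mathcal P_{60\tau}=\mathcal P_d$. There are $48\tau$ homogeneous linear equations in $48\tau+4$ unknowns, so a nonzero solution exists.

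Let $e$ be sparse with $e|_{\mathcal P_d}=\sigma$. Then

$$e(Df)=\sum_v\sum_{j=0}^3e_vQ_j(\beta_v)f(\gamma^{v+j}).$$

Each group of $45$ consecutive positions contributes at most $48$ evaluation points. So $f\mapsto e(Df)$ is a linear combination of evaluations at at most $48\tau$ points. It vanishes on $\mathcal P_{48\tau}$, and interpolation shows that it vanishes on all polynomials. Consequently $e$ belongs to the efficiently computable space

$$W=\{e\in F^N:\ e(Dx^k)=0\text{ for }0\le k<N,\ \text{ and }\ e|_{\mathcal P_d}\in F\sigma\}.$$

**Step 2: The dimension of $W$ is at most four.** The subspace $W_0=\{e\in W:e|_{\mathcal P_d}=0\}$ has codimension at most one. Write $Q_j=\sum_lQ_{j,l}x^l$ and $B_l(z)=\sum_jQ_{j,l}z^j$. Then

$$Dx^k=\sum_lB_l(\gamma^k)\,x^{k+l}.$$

Let $L\le12\tau$ be the largest index with $B_L\neq0$. This polynomial has degree at most three, and the $\gamma^k$ with $0\le k<N$ are distinct. So the set $K=\{0\le k<N:B_L(\gamma^k)=0\}$ has at most three elements.

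Suppose that $e\in W_0$ and $e(x^{k+L})=0$ for all $k\in K$. We have $e(x^j)=0$ for $j<L$, because $L<d$. For $k\notin K$, the equation $e(Dx^k)=0$ expresses $e(x^{k+L})$ as a linear combination of earlier moments.

By induction, $e(x^j)=0$ for all $j<N$. The $\beta_v$ are distinct, so $e=0$. Hence $\dim W_0\le3$ and $\dim W\le4$.

**Step 3: The positions.** By Gaussian elimination, choose $\dim W$ coordinates on which restriction is injective on $W$. Every candidate $e$ is a nonzero element of $W$, so it is nonzero on one of these coordinates. ∎

### B.2 Proof of Proposition 4.1

Since $3d<N$, polynomials $f,g,h$ of degree at most $d$ satisfy

$$\sum_v\mu_vf(\beta_v)g(\beta_v)h(\beta_v)=f(0)g(0)h(0).$$

If everyone is honest, the state after step 2 of Protocol 2 is therefore

$$|\Omega\rangle=\sum_{f,g,h\in\mathcal P_{d+1}}\chi\big(f(0)g(0)h(0)\big)\,|f(\beta),g(\beta),h(\beta)\rangle .$$

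All checks give zero on $|\Omega\rangle$. For the $X$-checks, adding a multiple of $x^k$ with $1\le k\le d$ does not change a constant coefficient. For the $Z$-checks, $\sum_v\mu_v\beta_v^kf(\beta_v)=0$ because $x^kf$ has degree below $N$ and vanishes at zero.

Now fix a nonzero branch, and let $A$ be the members corrupted by the end of step 2. At the positions of the other members, the prescribed gate is applied and teleportation is exact. At the positions of $A$, the effect is a linear map from the released qudits to the returned qudits and the adversary's state. Pauli operators span all operators, so the vector before the checks has the form

$$\sum_E E|\Omega\rangle\otimes|\phi_E\rangle,$$

where $E$ ranges over the Paulis supported at the positions of $A$.

Suppose that $E$ acts as $X^eZ^{e'}$ on one of the three registers. The checks on that register have the deterministic outcomes

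$$\sum_v(\beta_ve'_v)\,\beta_v^{k-1}\qquad\text{and}\qquad\sum_v(\mu_v\beta_ve_v)\,\beta_v^{k-1},\qquad1\le k\le d.$$

Each of the six lists of outcomes is thus the restriction to $\mathcal P_d$ of a sparse vector supported at the positions of $A$. Only terms matching the announced outcomes contribute to the branch.

If all outcomes are zero, each of the six vectors has at most $45\tau\le d$ nonzero entries and annihilates $\mathcal P_d$. They all vanish, so only $E=I$ contributes. Converting $|\Omega\rangle$ to coefficients leaves the constant coefficients in the state $|\mathrm{CCZ}\rangle$.

If some list is nonzero, apply Lemma 4.1 to it. At least one term contributes to the branch, so one of the resulting positions belongs to a member of $A$. Output the owners of these positions. ∎

### B.3 Proof of Proposition 4.2

**Step 1: Toffoli gates.** Repeat Protocol 2, shrinking the committee after each failure. Any required number $K$ of copies of $|\mathrm{CCZ}\rangle$ is obtained within $K+t$ attempts. By Fact 2.1, each copy is independent of everything else.

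Given data $|x,y,z\rangle$, add it to one copy and measure that copy. The outcomes $a,b,c$ are uniform and independent of the data, which acquires the phase

$$\chi\big((x+a)(y+b)(z+c)\big).$$

Apart from $xyz$, all terms have degree at most two. They are removed by $Z$ gates and by gates $|x,y\rangle\mapsto\chi(cxy)|x,y\rangle$, which are Fourier conjugates of linear maps. Conjugating the resulting gate by $\mathsf F$ on the third qudit gives $|x,y,z\rangle\mapsto|x,y,z+xy\rangle$.

**Step 2: Real qubit gates.** On embedded qubits, this is the Toffoli gate, while $X^1$ and addition give $X$ and CNOT. Fix $\theta$ with $\mathrm{Tr}\,\theta=1$. The phases $\chi(\theta x)$ and $\chi(\theta xy)$ give $Z$ and CZ. A Fourier-basis measurement with outcome $z$ is a qubit $X$-measurement with outcome $\mathrm{Tr}\,z$, together with independent uniform randomness.

To prepare $|+\rangle=|0\rangle+|1\rangle$, start with $\sum_{x\in F}|x\rangle$. Compute $x^2+x$ into a fresh qudit, using a Toffoli gate and a temporary copy of $x$ that is then uncomputed. Measuring the fresh qudit leaves $|x_0\rangle+|x_0+1\rangle$. A suitable $x_0$ is found from the outcome by linear algebra over $\mathbb F_2$, and shifting by it gives $|+\rangle$.

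To apply a Hadamard gate, apply CZ to the data and $|+\rangle$, measure the data in the $X$ basis, and correct the other qubit by $X$ if needed. The announced outcome is uniform.

A player can now teleport in a *qubit*, using the pair $|00\rangle+|11\rangle$ and two broadcast bits. The machine's half remains an embedded qubit whatever the player does.

**Step 3: Exact eigenstates by majority.** Let $O$ be a qubit observable with eigenvalues $\pm1$ and $ZOZ=-O$. Suppose that $\mathbf L$ can apply controlled-$(O\otimes O)$, and hence measure $O\otimes O$ using a $|+\rangle$ ancilla.

Each player $i$ teleports in a $+1$ eigenstate of $O$. The machine takes a fresh qubit $R$ and measures $O_RO_i$ for every $i$. Expand the state in the joint eigenbasis of $O_R,O_1,\dots,O_n$. In every term consistent with the outcomes, the outcome for each honest $i$ equals the eigenvalue of $O_R$.

Honest players form a majority, so that eigenvalue is the majority outcome in every surviving term. After a possible $Z$ correction, $R$ is exactly the $+1$ eigenstate of $O$. By Fact 2.1, it is independent of everything else.

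**Step 4: Phase gates.** First take $O=Y$. Since $Y\otimes Y=-XZ\otimes XZ$, its controlled version uses only CNOT, CZ and $Z$. Step 3 produces $|0\rangle+i|1\rangle$.

Apply CNOT from a data qubit to this state and measure the latter. The outcome is uniform, and the data undergoes $S=\mathrm{diag}(1,i)$ or $S^\dagger$, up to a global phase. A $Z$ correction gives $S$ in both cases.

Next take $O=TXT^\dagger=e^{-i\pi/4}SX$, so that $O\otimes O=-i\,SX\otimes SX$. Its controlled version uses CNOT, controlled-$S$ and an $S^\dagger$ on the control. Controlled-$S$ is obtained by computing an AND with a Toffoli gate, applying $S$ and uncomputing. Step 3 produces $T|+\rangle$. Injecting it in the same way gives $T$, with a uniform outcome and a possible $S$ correction.

All resource states can be prepared in advance, in the order $|\mathrm{CCZ}\rangle$, $|+\rangle$, $S|+\rangle$, $T|+\rangle$. Each state of a later type consumes $O(n)$ states of earlier types, so the total cost is $\mathrm{poly}(n,s)$. ∎

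### B.4 Proof of Theorem 4.1

By Theorem 3.1 and transitivity, it suffices to emulate $\mathbf Q$ using $\mathbf L$.

The players first perform the preparation of Proposition 4.2, with one extra $|+\rangle$ state for each possible input. They represent each qubit of $\mathbf Q$ by an embedded qubit. Gates are applied by Proposition 4.2, and inputs arrive by qubit teleportation. Creation, measurement and release use the corresponding instructions of $\mathbf L$.

The simulator runs the entire preparation itself, playing $\mathbf L$ and the honest players. This is possible because no input is involved. At its end, every resource state is a fixed pure state independent of everything else, and the other registers used in the preparation are never used again.

We show that, after each instruction, the embedded data in the real execution and the data of $\mathbf Q$ have the same joint state with the rest of the execution.

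*Creation, measurement and release.* These act identically on the data. The simulator forwards announced results and any qubit released to a corrupt player.

*Gates.* Each gadget applies exactly the intended gate for every announced outcome, and the distribution of outcomes does not depend on the data. The simulator samples them by running the gadget on dummy qubits.

*Input from a player corrupted before its Bell measurement.* The simulator prepares the entangled pair and gives one half to the adversary. It corrects the other half according to the two bits received, and submits it to $\mathbf Q$. This is exactly the real operation.

*Input from a player honest at its Bell measurement.* The outcome consists of two uniform bits independent of the input, and these are the player's only record of it. The simulator announces two uniform bits.

If the player remains honest until delivery, both machines receive the input unchanged. Otherwise the simulator obtains the undelivered ideal input and gives the adversary the same two bits as the player's record. If the adversary substitutes other bits, the simulator applies the Pauli operator by which the two corrections differ. It then submits the qubit to $\mathbf Q$, again reproducing the real operation.

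By induction, the adversary's final states are equal. The protocol uses $\mathrm{poly}(n,s)$ instructions of $\mathbf L$ in the worst case, and both simulators run in polynomial time. ∎

## Appendix C. The Threshold: Deferred Proof for Section 5

### C.1 Proof of Corollary 5.1

Existence follows from Theorem 4.1. For the converse, due to [3], suppose that $4\le n\le4t$. Partition the players into four nonempty groups $G_1,\dots,G_4$, each of size at most $t$.

Run the sharing phase with nobody corrupt. It defines an encoding of the secret into the players' registers, with Kraus operators $V_k$.

Name a recipient in $G_1$. The adversary may corrupt either $G_3$ or $G_4$, apply any unitary to its registers, and then follow the reconstruction protocol. Perfect security says that a single recovery channel corrects all these errors. By the Knill–Laflamme conditions [21],

$$V_k^\dagger E_3^\dagger E_4V_l\propto I$$

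for all $k,l$ and all operators $E_3$ on $G_3$ and $E_4$ on $G_4$.

The products $E_3^\dagger E_4$ span all operators on $G_3\cup G_4$. Erasure of these two groups is therefore correctable, so $G_1\cup G_2$ can recover the secret. Naming a recipient in $G_3$ shows in the same way that $G_3\cup G_4$ can recover it from the same encoding. This contradicts the no-cloning theorem. ∎
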